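\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\need}{need}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\defect}{defect}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Har}{Har}

\begin{document}
\title{On the Asymptotic Form of Kriesell's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f(k)$ be the least edge-connectivity of a terminal set that forces $k$ edge-disjoint Steiner trees in every multigraph. Kriesell conjectured that $2k$ suffices. Lau proved $f(k)\le 24k$, West and Wu lowered this to $6.5k$, and DeVos, McDonald and Pivotto to $5k+4$. We prove that $f(k)/k$ converges, and that its limit is the integrality gap $\gamma$ of the cut relaxation for node-weighted Steiner tree when non-terminals have degree at most three. We also prove $2\le\gamma\le 5/2$. Hence $(5/2+o(1))k$-edge-connectivity suffices to pack $k$ Steiner trees, and Kriesell's conjecture holds asymptotically if and only if $\gamma=2$.
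\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a multigraph and let $T\subseteq V$ be a set of at least two \emph{terminals}. A \emph{$T$-tree}, or Steiner tree, is a tree in $G$ that contains $T$ and has all its leaves in $T$. Write $f(k)$ for the least $\lambda$ such that $k$ edge-disjoint $T$-trees exist whenever $T$ is $\lambda$-edge-connected. When $T=V$, connectivity $2k$ is enough by the theorem of Tutte and Nash-Williams. Kriesell \cite{Kr} conjectured that it is always enough, and proved this when all non-terminals have even degree. Frank, Kir\'aly and Kriesell \cite{FKK} obtained $3k$ when the non-terminals are independent.

The first linear bound for general graphs is due to Lau \cite{Lau}, who reached $24k$. It was followed by the $6.5k$ of West and Wu \cite{WW} and the $5k+4$ of DeVos, McDonald and Pivotto \cite{DMP}. Each of these proofs rests on an extension theorem, which must complete an adversarial labelling of the edges at one vertex. Such theorems are delicate. Zeng \cite{Zeng} recently refuted the one Lau used for Steiner forests, and repaired it to obtain $32k$ for that problem.

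We take a different route, and show that packing many trees is asymptotically the same problem as finding one cheap tree. Call $(G,T)$ \emph{subcubic} if every non-terminal has degree at most three and no edge joins two terminals. Let $\gamma$ be the least number with the following property: if $(G,T)$ is subcubic, $T$ is $\lambda$-edge-connected, and the non-terminals have costs $c\ge0$, then some $T$-tree costs at most $\gamma\,c(V\setminus T)/\lambda$. We will see in Section \ref{sec:pack} that $\gamma$ is exactly the integrality gap of the usual cut relaxation of node-weighted Steiner tree on subcubic instances.

\begin{theorem}\label{thm:main}
$\lim_{k\to\infty}f(k)/k=\gamma$.
\end{theorem}

\begin{theorem}\label{thm:gap}
$2\le\gamma\le5/2$.
\end{theorem}

\begin{corollary}
For every $\varepsilon>0$ there is $k_0$ such that, for $k\ge k_0$, every multigraph in which $T$ is $(5/2+\varepsilon)k$-edge-connected has $k$ edge-disjoint $T$-trees.
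\end{corollary}

The threshold $k_0$ does not depend on $G$ or on $|T|$, and most of our work goes into this uniformity. We do not prove that $\gamma=2$, so Kriesell's conjecture remains open even asymptotically, and we do not treat Steiner forests. Theorem \ref{thm:main} shows that any better bound on $\gamma$ passes to the packing problem without loss, and that one instance with gap above $2$ would refute the conjecture.

\section{Preliminaries}

In a subcubic instance, two $T$-trees are edge-disjoint exactly when they share no non-terminal. By the minimax theorem, if $T$ is $\lambda$-edge-connected in such an instance, some random $T$-tree contains each non-terminal with probability at most $\gamma/\lambda$.

\begin{definition}
A \emph{cell} is a component of $G-T$ together with its edges to $T$, the terminal ends of these edges being treated as distinct vertices. If a cell is a tree whose leaves are these ends, a path between two of its leaves is a \emph{link}. A subcubic instance has \emph{width $r$} if every cell is such a tree, with at most $r$ leaves and at most $r$ links.
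\end{definition}

We regard a link also as an edge between its two terminals. Loops are always discarded.

We use Mader's theorem \cite{Mader}: at a vertex of degree other than $3$ that meets no cut edge, some pair of edges can be split off without changing the edge-connectivity between any two other vertices. For the Tutte--Nash-Williams theorem, Rado's theorem and perfect graphs we refer to \cite{Sch}. We need four further results. In the first, $T$ is \emph{$\lambda$-element-connected} if any two terminals are joined by $\lambda$ paths that share no edge and no non-terminal.

\begin{theorem}[Hind and Oellermann \cite{HO}; see \cite{CK}]\label{thm:HO}
If $T$ is $\lambda$-element-connected and $e$ joins two non-terminals, then $T$ is $\lambda$-element-connected in $G-e$ or in $G/e$.
\end{theorem}

\begin{theorem}[Cohen; Br\"and\'en \cite{Br}, extending \cite{MSS}]\label{thm:KS}
Positive semidefinite matrices with sum $I$, each of trace at most $\theta$, can be partitioned into $s$ classes whose sums have norm at most $(1+\sqrt{s\theta})^2/s$.
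\end{theorem}

\begin{theorem}[Pippenger and Spencer \cite{PS}; Kahn \cite{Kahn}]\label{thm:PS}
For all $F$ and $\sigma>0$ there is $\delta>0$ such that the following holds for large $m$. A hypergraph with edges of size at most $F$, degrees at most $m$ and codegrees at most $\delta m$ is a union of at most $(1+\sigma)m$ matchings.
\end{theorem}

\begin{theorem}[Beck--Fiala rounding; see \cite{KLRTVV}]\label{thm:BF}
Take finitely many random vectors, each with finitely many values, all nonnegative and of coordinate sum at most $s$. One can fix a value of each so that their sum is within $2s$ of its expectation in every coordinate.
\end{theorem}

\section{When one cheap tree is enough}

We first prove Theorem \ref{thm:gap}. The harmonic potential and the random choice of paths come from work on approximating Steiner trees \cite{BGRS,GORZ,TZ}; see \cite{AHS} for node costs. Here we compare the resulting tree with the undirected cut bound.

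\begin{proof}[Proof of Theorem \ref{thm:gap}]
A cycle alternating between $n$ terminals and $n$ non-terminals of unit cost shows $\gamma\ge2(n-1)/n$.

For the upper bound, note that in a subcubic instance $\lambda$-edge-connectivity implies $\lambda$-element-connectivity. Repeated use of Theorem \ref{thm:HO} gives disjoint connected sets $K$ of non-terminals with this property: if $R_K$ is the set of terminals adjacent to $K$, then every nonempty $Y\subsetneq T$ splits at least $\lambda$ of the sets $R_K$.

A \emph{bundle} is a set of paths, each joining two terminals through non-terminals. If $n_v$ of them contain the non-terminal $v$, its potential is $\sum_vc(v)\Har(n_v)$, where $\Har(n)=1+\dots+1/n$. Among all families of bundles whose paths together form a spanning tree on $T$, take one of least total potential. Give each path $P$ the weight $\sum_{v\in P}c(v)/n_v$, with $n_v$ computed in its own bundle. The total weight $W$ is at least the cost of the union of the paths. Deleting any set of paths lowers the potential by at least their weight.

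Let $Q_s$ be the partition of $T$ into the components formed by the paths of weight at most $s$, so that $W=\int_0^\infty(|Q_s|-1)\,ds$. For $R\subseteq T$, let $n_R(s)$ be the number of parts meeting $R$. If we identify $R$ and keep a minimum spanning tree, the paths left out have weight $\int(n_R(s)-1)\,ds$. By minimality,
\begin{equation}\label{eq:drop}
\int_0^\infty(n_R(s)-1)\,ds\ \le\ \text{the potential of any bundle forming a spanning tree on }R.
\end{equation}

Fix $K$ with $|R_K|\ge2$, and a tree with leaf set $R_K$ and interior in $K$. Choose $a,b\in R_K$ that lie in different parts of $Q_s$ whenever $n_{R_K}(s)\ge2$, and let $Z$ be the $a$--$b$ path of the tree. By \eqref{eq:drop} for $\{a,b\}$, these values of $s$ have measure at most $c(Z)$.

Direct the branches hanging from $Z$ away from it. Let each of their inner vertices pick a uniformly random child. The \emph{representative} of a vertex is the leaf reached by following these picks. List $a$, the representatives of the branches in order along $Z$, and $b$, and join consecutive members of the list. At each vertex off $Z$ with two children, also join the representatives of the children. These paths form a spanning tree on $R_K$.

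Each vertex of $Z$ lies on at most two of the paths. By induction down a branch, each edge off $Z$ lies on two in expectation, so each vertex off $Z$ lies on at most three in expectation. Since $\Har(n)\le(n+1)/2$, the expected potential is at most $\frac32c(Z)+2c(K\setminus Z)$. Adding our two applications of \eqref{eq:drop},
\[
\int_{\{s:\,n_{R_K}(s)\ge2\}}n_{R_K}(s)\,ds\le\tfrac52c(K).
\]
When $|Q_s|\ge2$, every part splits at least $\lambda$ sets $R_K$, so the integrands add up over $K$ to at least $\lambda|Q_s|$. Thus $\lambda W\le\frac52c(V\setminus T)$.
\end{proof}

\section{Statement and Proof of the Rounding Theorem}

The next theorem turns a random $T$-tree into a packing, provided that the tree lies almost entirely in a sparse random set of cells.

\begin{theorem}[Rounding Theorem]\label{thm:round}
For all $r$ and $0<\varepsilon<1/10$ there is $\eta>0$ such that the following holds for every $D\ge1$ and all $k\ge k_0(r,\varepsilon,D)$. Let $(G,T)$ have width $r$. Let $\cG$ contain each cell independently with probability $p\le D/k$, and let $S$ be a random $T$-tree on the same probability space. Suppose that
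\begin{enumerate}
\item each non-terminal lies in $S$ with probability at most $1/k$;
\item for each cell $K$, the probability that $S$ uses $K$ and $K\notin\cG$ is at most $\eta/k$.
\end{enumerate}
Then $G$ has at least $(1-5\varepsilon)k$ edge-disjoint $T$-trees.
\end{theorem}

The proof has three parts. Part 1 replaces connectivity by a system of local tasks, in such a way that each cell matters to boundedly many of them. Part 2 builds almost $k$ disjoint subgraphs that carry out every task nearly as often as $S$ does, and leaves a small reserve of cells untouched. Part 3 uses the reserve to connect all these subgraphs.

Let $H$ be the multigraph of links on $T$. Each link is contained in $S$ with probability at most $1/k$. We call the vertices of a contraction of $H$ \emph{nodes}. A set of links in such a contraction is \emph{solid} if, in the subgraph they form, the ends of each link have effective resistance at most $k^{-1/2}$.

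\begin{definition}
A \emph{task system} is a finite set of tasks, each with its own set of \emph{options}. An option has a link, and may have a task as its \emph{successor}. A \emph{chain} is a sequence of options, each belonging to the successor of the previous one. A \emph{run} of a task $q$ is a chain that starts with an option of $q$ and ends with an option without successor. The system is \emph{$F$-bounded} if
\begin{enumerate}
\item every chain has at most $F$ options;
\item every task has between $k/F$ and $Fk$ options, and is the successor of at most $Fk$ options;
\item at most $F$ options have their links in any one cell.
\end{enumerate}
A \emph{schedule} is a random set of \emph{active} tasks, each choosing an option whose link is contained in $S$ and whose successor, if any, is active. Let $\act(q)$ be the probability that $q$ is active. Subgraphs $G_1,\dots,G_{k'}$ of $G$ \emph{$\xi$-follow} the schedule if every task $q$ has a run with all its links in $G_i$ for at least $(\act(q)-\xi)k'$ values of $i$.
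\end{definition}

All subgraphs $G_i$ are taken to include the vertices of $T$. For a partition $Q$ of $T$, we write $G_i/Q$ for the result of identifying each part.

\subsection{Rounding Theorem Proof Part 1: From connectivity to local tasks}

\begin{lemma}\label{lem:local}
For all $r$, $C\ge1$ and $0<\tau<1/4$ there are $F$ and $\xi>0$ such that the following exist for large $k$:
\begin{itemize}
\item contractions $H_1=H$ and $H_{t+1}=H_t/N_t$, with $|N_t|\ge2$, ending in a single node;
\item disjoint sets of links $E_t$, with $E_t$ solid in $H_t$;
\item an $F$-bounded task system with a schedule.
\end{itemize}
For a set $Y$ of nodes of $H_t$, let $d_t(Y)$ count the links of $E_1\cup\dots\cup E_t$ leaving $Y$. Call $Y$ \emph{large} if $d_t(Y)>Ck$, and \emph{small} otherwise. Then for every $t$:
\begin{enumerate}
\item[(i)] If $Y$ splits $N_t$, then $d_t(Y)\ge k/2$.
\item[(ii)] Let $Q$ partition the nodes of $H_t$, with $s$ parts meeting $N_t$, of which $b$ are large. Let $G_1,\dots,G_{k'}$ $\xi$-follow the schedule, and let $c_i$ be the number of components of $G_i/Q$ meeting $N_t$. Then the average of $c_i-1$ is at most $\max(b-1,0)+6\tau(s-1)$.
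\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=16C+2$, $s_0=2\beta/\tau^2$, $\xi=\tau2^{-s_0}/3$, and
\[
L=2^{\lceil\beta/\xi\rceil+1},\qquad L_1=\lceil L/\tau\rceil,\qquad L_2=\lceil8(L_1+1)/\tau\rceil,\qquad L_3=12CL_2.
\]
In this proof, constants depend only on $r,C,\tau$. We maintain a random spanning tree $S_t$ of $H_t$. The links of $S_1$ are contained in $S$, and $S_{t+1}\subseteq S_t$.

Suppose that $H_t$ has $n\ge2$ nodes. Let $E_t$ be a maximal solid set disjoint from the earlier ones. Call a link of $H_t$ \emph{firm} if it lies in $E_1\cup\dots\cup E_t$, and \emph{loose} otherwise. A union of solid sets is solid, so no nonempty set of loose links is solid.

There are fewer than $k^{2/3}n$ loose links. Otherwise take $\lceil k^{2/3}n\rceil$ of them, which have at most $k^n$ maximal forests, and repeatedly delete a link of resistance above $k^{-1/2}$ until none is left. The resistance of a link is the fraction of maximal forests containing it. So each deletion, apart from at most $n$ deletions of bridges, multiplies the number of maximal forests by less than $1-k^{-1/2}$. This gives $k^{2/3}n-n\le k^{1/2}n\ln k$, which is false. Hence $S_t$ has at most $k^{-1/3}n$ loose links in expectation.

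If some two nodes are separated by no small set, let them form $N_t$, create no tasks, and take any spanning tree $S_{t+1}\subseteq S_t$. Both (i) and (ii) are immediate. So assume that any two nodes are separated by a small set. In particular they are joined by at most $Ck$ firm links.

\medskip\noindent\emph{Choosing a region.}
For a set $X$ of nodes, let $S[X]$ be the forest of firm links of $S_t$ inside $X$. Its number of components is at most one more than the number of links of $S_t$ at $X$ that are loose or leave $X$.

If $n<L$, let $X$ consist of all nodes. Otherwise, repeatedly remove an inclusion-minimal set of at least $L$ nodes that sends at most $2Ck$ firm links to the other remaining nodes, until fewer than $L$ nodes remain. Say that $X_1,\dots,X_m$ are removed. Then $\sum_jd_t(X_j)\le4Ckm$. Moreover, for $X=X_j$,
\begin{equation}\label{eq:unbreak}
|X\cap Y|<L\quad\text{or}\quad|X\setminus Y|<L\qquad\text{for every small }Y,
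\end{equation}
since one of these two sets sent at most $2Ck$ firm links to the other remaining nodes when $X$ was removed.

If $m\ge n/L_3$, averaging gives an $X=X_j$ with $|X|\le4L_3$, with $d_t(X)\le16Ck$, and meeting at most one loose link of $S_t$ in expectation. In this case, and also when $n<L$, we have
\[
\textbf{Case 1: }|X|\le4L_3\text{, and $S[X]$ has at most $\beta$ components in expectation.}
\]
If $m<n/L_3$, the forests $S[X_j]$ have at most $(4C+1)m+2k^{-1/3}n\le6Cn/L_3$ components in total, in expectation, and they cover at least $n/2$ nodes. So some $X=X_j$ satisfies
\[
\textbf{Case 2: }\text{\eqref{eq:unbreak} holds, and $S[X]$ has at most $|X|/L_2$ components in expectation.}
\]

\medskip\noindent\emph{The common construction.}
In each case we will specify $N=N_t\subseteq X$, some edge-disjoint subforests of $S[X]$ called \emph{clusters}, each with at most $4L_3$ nodes, and some tasks, certain of which are \emph{goals}. A link is \emph{marked} if it lies on a path between two nodes of $N$ inside a cluster. An option \emph{occurs} in a cluster if it belongs to a run of a goal that uses only marked links of that cluster.

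Fix a small constant $\zeta>0$. We \emph{clean} the construction by applying two rules as long as possible.
\begin{itemize}
\item If an option occurs with positive probability below $\zeta/k$, discard, in every outcome, the cluster in which it occurs.
\item If a task has at least one but fewer than $\zeta k$ options that occur with positive probability, discard all clusters in which they occur.
\end{itemize}
Each application discards at most $\zeta$ clusters in expectation, and each option or task triggers a rule at most once. Afterwards we keep only the options that occur with positive probability, and their tasks. A task is active when one of its options occurs, and it chooses such an option. This is a schedule.

Next, delete one uniformly random marked link from each remaining cluster that has one. What is left of $S_t$ is connected once $N$ is contracted, and we let $S_{t+1}$ be a spanning tree of it. A marked link is deleted with probability at least $1/(4L_3)$, and never returns. So every link $e$ satisfies
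\[
\sum_t\Pr[e\text{ is marked at step }t]\le4L_3/k.
\]
Thus $e$ belongs to kept options at no more than $4L_3/\zeta$ steps. In both cases below, chains have bounded length, each task has $O(k)$ options and succeeds $O(k)$ options, and each link is in $O(1)$ options per step. The whole system is therefore $F$-bounded for a constant $F$.

\medskip\noindent\emph{Case 1.}
Start with $N=X$. Suppose that for some nonempty $Z\subsetneq N$, with probability above $\xi$ no component of $S[X]$ meets both $Z$ and $N\setminus Z$. Replace $N$ by the larger of these sets, and repeat. Each replacement lowers the expected number of components meeting $N$ by more than $\xi$. So if $|X|\ge L$, we stop with $|N|\ge2$. If $n<L$, no replacement happens, because $S[X]=S_t$ with probability at least $1-Lk^{-1/3}$.

The only cluster is $S[X]$. Consider the following properties of a graph on $X$: for each nonempty $Z\subsetneq N$, that it has a path from $Z$ to $N\setminus Z$; and that at most $\beta/\tau$ of its components meet $N$. A task consists of one such property and a set $\Pi$ of pairs from $X$ that lacks it. The task has an option for each firm link inside $X$ whose pair of ends is not in $\Pi$. The successor is obtained by adding this pair to $\Pi$, and there is none if the property then holds. The goals are the tasks with $\Pi=\emptyset$.

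There are $O(1)$ tasks and $O(k)$ options, so for small $\zeta$ cleaning discards the cluster with probability at most $\xi$. The goal of each $Z$ is then active with probability at least $1-2\xi$, which gives (i). By Markov's inequality the goal of the last property, if there is one, is active with probability at least $1-\tau-\xi$.

For (ii), if $c_i>1$ then $G_i$ has no run for one of the at most $2^s$ sets $Z$ cut out of $N$ by unions of parts. When $s\le s_0$, the average of $c_i-1$ is therefore at most $3\xi2^s(s-1)\le\tau(s-1)$. When $s>s_0$, the last property bounds it by $\beta/\tau+3\tau(s-1)\le4\tau(s-1)$.

\medskip\noindent\emph{Case 2.}
Call a node of $X$ \emph{light} if it lies in a small set $Y$ with $|X\cap Y|<L$. A light node has at most $LCk$ firm links inside $X$. Any two nodes are separated by a small set, so by \eqref{eq:unbreak} at most one node of $X$ is not light. If there is one, call it $h$.

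Root each component of $S[X]$. While some node has at least $L_2$ proper descendants, take a lowest such node $v$, and child subtrees of $v$ with at least $L_2$ and fewer than $2L_2$ nodes in total. With $v$ they form a cluster, which \emph{owns} its nodes other than $v$. Delete the owned nodes and repeat. What remains of the component is a last cluster, owning all its nodes. Every cluster has at most $2L_2$ nodes, and there are at most $2|X|/L_2$ clusters in expectation.

Give each node one of $(2L_2)^3$ \emph{tags}, and discard the clusters in which a tag repeats. Averaging over random tags, we can fix them so that the discarded clusters own at most $2|X|/L_2$ nodes in expectation.

A task is a triple $(w,I,j)$, with $w$ light, $I$ a set of fewer than $L_1$ tags, and $0\le j<4L_2$. Each firm link $ww'$ inside $X$ gives it options as follows. If $w'=h$, there is one option, without successor. Otherwise there is an option with successor $(w',I,j+1)$. If also $w'\in N$, there is a second one that adds the tag of $w'$ to $I$, and has no successor if $I$ then has $L_1$ tags. Options whose successor would have $j=4L_2$ are omitted. Each light $u\in N$ has the goal $(u,\{\text{tag of }u\},0)$. A run of this goal is a walk from $u$ that reaches $h$ or visits $L_1$ distinct nodes of $N$.

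Say that a light $u\in N$ is \emph{served} if the cluster owning it is not discarded, and contains $h$ or at least $L_1$ nodes of $N$. A depth-first walk along the marked links then shows that the goal of $u$ is active. Start with $N=X$. As long as possible, either apply a cleaning rule or remove from $N$ a light node that is served with probability below $1-\tau$. Occurrences only disappear during this process. There are $O(|X|)$ tasks and $O(k|X|)$ options, so for small $\zeta$ the clusters discarded by cleaning own at most $\tau|X|/4$ nodes in expectation.

In a fixed outcome, a cluster that is never discarded owns fewer than $L_1$ nodes that were unserved when they were removed. Therefore
\[
\tau|X\setminus N|\le(L_1+1)\cdot2|X|/L_2+\tau|X|/4\le\tau|X|/2,
\]
and $|N|\ge2$. Every remaining goal is active with probability at least $1-\tau$.

For (i), let a small $Y$ split $N$. By \eqref{eq:unbreak}, one of its sides has fewer than $L$ nodes of $X$. That side contains a light $u\in N$, and every run of $u$ leaves it. So $d_t(Y)\ge(1-\tau)k$.

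For (ii), each goal lacks a run in at most $2\tau k'$ of the $G_i$. First suppose that some small part $Y$ has at least $L$ nodes of $X$. By \eqref{eq:unbreak}, fewer than $L$ nodes of $X$ lie outside $Y$, they are light, and every run of a goal outside $Y$ visits $N\cap Y$. Choosing one goal in each other part that meets $N$, we see that the average of $c_i-1$ is at most $2\tau(s-1)$.

Now suppose that every small part has fewer than $L$ nodes of $X$, so that $h$, if it exists, is in a large part. Choose one goal in each small part meeting $N$. Consider a component of $G_i/Q$ that meets $N$ and contains none of the $b$ large parts. Either it contains a chosen goal without a run in $G_i$, or it contains at least $L_1/L\ge1/\tau$ of the $s$ parts. So the average of $c_i$ is at most $b+3\tau s$. This gives (ii) for $s\ge2$, and the case $s=1$ is trivial.
\end{proof}

\subsection{Rounding Theorem Proof Part 2: Carrying out the tasks}

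\begin{lemma}\label{lem:realize}
Let $\rho=1/\lceil1/\varepsilon\rceil$. For all $F$ and $\xi>0$ there is $\eta=\eta(F,\xi,\varepsilon)>0$ such that the following holds for every $D$ and all large $k$, under the hypotheses of Theorem \ref{thm:round}. Given an $F$-bounded task system with a schedule, and disjoint sets $E_t$ that are solid in contractions $H_t$ of $H$, there are a set $R$ of cells and subgraphs $G_1,\dots,G_{k'}$, with $(1-5\varepsilon)k\le k'\le k$, such that:
\begin{enumerate}
\item[(i)] the $G_i$ $\xi$-follow the schedule, and share no non-terminal with each other or with a cell of $R$;
\item[(ii)] for every $t$ and every cut of $H_t$, at least a $\rho/2$ fraction of the links of $E_t$ in the cut belong to cells of $R$.
\end{enumerate}
\end{lemma}

For a cell $K$, let $V(K)$ consist of the tasks with an option in $K$ and the successors of those options. We say that $K$ is \emph{at} each task of $V(K)$. Thus $|V(K)|\le2F$, and at most $2Fk$ cells are at any task.

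A \emph{use} is a nonempty set of options of distinct tasks, with links in one cell, such that the non-terminals of these links form a connected set. That set is its \emph{footprint}. Given nonnegative weights on the uses, let $\cov(q)$ be the weight of the uses containing an option of $q$, and let $\load(v)$ be the weight of those whose footprint contains $v$. Let $\need(q)$ be the weight of those containing an option with successor $q$, and put
\[
\defect(q)=\min\{\need(q),\,1-\cov(q)\}.
\]

\begin{definition}
An \emph{$(M,\delta)$-pattern} is a nonnegative weighting of the uses, together with a partition of the tasks into \emph{slots}, such that
\begin{enumerate}
\item $\cov(q)\le1$ for all $q$, and the tasks of each use of positive weight form a union of slots;
\item the uses in any one cell have total weight at most $M/k$;
\item for two tasks in different slots, the uses involving both have total weight at most $\delta$.
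\end{enumerate}
\end{definition}

A pattern is spread thinly enough to be realized many times over, in disjoint ways. We obtain patterns by conditioning on a bounded amount of information per task. This is the only place where $\cG$ is needed.

\begin{lemma}\label{lem:pattern}
Let $\sigma,\delta>0$ and $\eta=\sigma/(12F)$. For some $M=M(F,\sigma,\delta,D)$ there is a random $(M,\delta)$-pattern such that, for all $v$ and $q$,
\[
\E\load(v)\le1/k,\qquad\E\cov(q)\ge\act(q)-\sigma,\qquad\E\defect(q)\le\sigma.
\]
\end{lemma}

\begin{proof}
The finitely supported random patterns with $\E\load(v)\le1/k$ and $\E\cov(q)\le\act(q)$ for all $v,q$ are closed under mixtures. Define the \emph{loss} at $q$ as $\act(q)-\E\cov(q)+\E\defect(q)$. By separation, it suffices to find, for any positive weights $w$ on the tasks, one such random pattern whose $w$-weighted average loss is at most $\sigma/2$.

\medskip\noindent\emph{Classes of similar weight.}
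For $q\ne q'$, let $A_{qq'}$ count the cells at both tasks, and put $A_{qq}=0$. The row sums of $A$ are at most $\Delta=4F^2k$. The vector $w'=\sum_{j\ge0}(A/2\Delta)^jw$ satisfies $w\le w'$, $\sum w'\le2\sum w$ and $Aw'\le2\Delta w'$.

Take an integer $J\ge216F^3/\sigma$ and a uniform $y\in[0,1]$, and put $q$ in class $\lfloor y+J^{-1}\log_Jw'(q)\rfloor$. Assign each cell $K$ to the highest class that meets $V(K)$. Let $g(q)$ count the cells at $q$ that are assigned to a class above that of $q$. At most $2\Delta/J$ cells at $q$ are at a task whose $w'$-weight exceeds $Jw'(q)$. Any other task is in a higher class with probability at most $1/J$. So we can fix $y$ with $\sum w(q)g(q)\le(3\Delta/J)\sum w$.

\medskip\noindent\emph{A gap in the codegrees.}
Put $\kappa=\sigma J^{-J}/24$ and $\theta_1=1$. Given $\theta_j$, call $q,q'$ \emph{close at scale $j$} if $A_{qq'}\ge\theta_jk$. This relation has degree at most $4F^2/\theta_j$. So a task lies in at most $s_j$ sets of at most $F$ tasks that are connected under it, for some $s_j=s_j(F,\theta_j)$. Choose $M_j>eD$ with $F\ln(2s_j)/\ln(M_j/eD)\le\kappa/2$, and put $\theta_{j+1}=\min\{\theta_j/2,\delta/M_j\}$.

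A cell is \emph{ambiguous} at scale $j$ if it is at two tasks with $\theta_{j+1}k\le A_{qq'}<\theta_jk$. Each cell is ambiguous at no more than $2F^2$ scales. A class of $n$ tasks is assigned at most $2Fkn$ cells. So it has a scale $j\le\lceil8F^4/\kappa\rceil$ at which at most $\kappa kn/(2F)$ of them are ambiguous. Fix this scale for the class.

\medskip\noindent\emph{The pattern on one class.}
Keep those options chosen by active tasks of the class whose cells are assigned to the class, are unambiguous, and lie in $\cG$. Group them into uses, by taking components of the relation that two links share a non-terminal. Split the tasks of each use into slots, by taking components under closeness. Every other task of the class is a slot by itself.

Let $\Sigma$ record these slots and which tasks of the class are active. Its entropy is at most $n\ln(2s_j)$. Put $\pi_K=\Pr[K\in\cG\mid\Sigma]$. Give a use in $K$ the weight $0$ if $\pi_K>M_j/k$. Otherwise its weight is the probability, conditional on $\Sigma$, that it is one of the uses just formed.

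Doing this for every class gives a pattern. Condition 1 holds because $\Sigma$ determines the slots. Condition 2 holds with $M=F\max_jM_j$, where $j\le\lceil8F^4/\kappa\rceil$. For condition 3, two tasks in different slots that share a use are not close, and they share an unambiguous cell. So they share fewer than $\theta_{j+1}k$ cells, each contributing at most $M_j/k$. The bounds $\E\load(v)\le1/k$ and $\E\cov(q)\le\act(q)$ are inherited from the schedule.

\medskip\noindent\emph{The loss.}
The events $K\in\cG$ are independent, so their mutual informations with $\Sigma$ add up to at most the entropy of $\Sigma$. The relative entropy of a coin of bias $\pi$ to one of bias $p$ is nonnegative and at least $\pi\ln(\pi/ep)$. Hence
\[
F\cdot\E\sum_{K:\,\pi_K>M_j/k}\pi_K\le\frac{Fn\ln(2s_j)}{\ln(M_j/eD)}\le\frac{\kappa n}2.
\]
It follows that
\[
\act(q)-\E\cov(q)\le Fg(q)/k+F\eta+z(q).
\]
The first term accounts for cells assigned elsewhere and the second for cells outside $\cG$. The term $z(q)$ accounts for ambiguous cells and cells with $\pi_K>M_j/k$, and it sums to at most $\kappa n$ over the class.

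If $q$ is active, then $\defect(q)\le1-\cov(q)$. If $q$ is inactive, then $\cov(q)=0$, and only cells assigned to higher classes contribute to $\need(q)$. So the loss at $q$ is at most $3Fg(q)/k+2F\eta+2z(q)$. Within a class, $w'$ varies by a factor of at most $J^J$. Each of these three terms therefore has $w$-weighted average at most $\sigma/6$.
\end{proof}

We now want a short list of patterns whose average is good at \emph{every} task. Independent samples would need a list whose length grows with the number of tasks. The next lemma lets us use different samples in different places, with seams that rarely fall in the same place.

\begin{lemma}\label{lem:label}
Let $\Gamma$ be a graph of maximum degree at most $\Delta$, where $\Delta\ge2$, and let $0<\alpha\le1$. Let $\Omega$ be a finite probability space of labels, in which each vertex has a set of \emph{bad} labels of probability at most $\alpha/3$. Then there are $\ell=\lceil\alpha^{-2}\ln\Delta\rceil$ labellings $V(\Gamma)\to\Omega$, none giving a vertex a bad label, such that the ends of each edge get different labels in at most $10\alpha\ell$ of them.
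\end{lemma}

\begin{proof}
Let $A$ be an adjacency matrix of $\Gamma$ with positive edge weights and spectral radius at most $\Lambda$. We will find a labelling such that multiplying the weights of its bichromatic edges by $1+\alpha$ leaves the spectral radius at most $(1+4\alpha^2)\Lambda$. Start with unit weights and do this $\ell$ times. An edge that is bichromatic $c$ times then satisfies $(1+\alpha)^c\le\Delta e^{4\alpha^2\ell}\le e^{5\alpha^2\ell}$, so $c\le10\alpha\ell$.

Take a positive vector $x$ with $Ax\le\Lambda x$. Put $w_{uv}=A_{uv}x_ux_v$ and $\vol(v)=\Lambda x_v^2\ge\sum_uw_{uv}$. Let $U\ne\emptyset$ be the set of vertices not yet labelled. Choose a label whose bad vertices in $U$ have volume at most $\frac\alpha3\vol(U)$. Among sets $W\subseteq U$ containing none of them, maximize $\alpha\vol(W)-w(W,U\setminus W)$. The largest such set has positive value, so $W\ne\emptyset$. Give $W$ this label, and continue with $U\setminus W$.

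Comparing $W$ with $W\setminus Z$ shows that $w(Z,U\setminus W)\le\alpha\vol(Z)+w(Z,W\setminus Z)$ for all $Z\subseteq W$. For any real function $\phi$, we integrate this over the sets $Z=\{u\in W:\phi_u^2>s\}$ and obtain
\begin{equation}\label{eq:hardy}
\sum_{u\in W,\ v\in U\setminus W}w_{uv}\phi_u^2\le\alpha\sum_{u\in W}\vol(u)\phi_u^2+\sum_{uv\in E(\Gamma[W])}w_{uv}|\phi_u^2-\phi_v^2|.
\end{equation}
Let $y$ be a unit vector, and put $\phi_v=y_v/x_v$ and $\mathcal E=\sum_{uv\in E(\Gamma)}w_{uv}(\phi_u-\phi_v)^2$. Then $\sum_v\vol(v)\phi_v^2=\Lambda$ and $y^{\mathsf T}Ay\le\Lambda-\mathcal E$. By Cauchy--Schwarz, $\sum_{uv}w_{uv}|\phi_u^2-\phi_v^2|\le\sqrt{2\Lambda\mathcal E}$.

Let $B$ be the part of $A$ on the bichromatic edges. Sum \eqref{eq:hardy} over all the sets $W$ and use $\phi_u\phi_v\le\phi_u^2+|\phi_u^2-\phi_v^2|$. This gives $y^{\mathsf T}By\le2\alpha\Lambda+2\sqrt{2\Lambda\mathcal E}$, and so
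\[
y^{\mathsf T}(A+\alpha B)y\le\Lambda-\mathcal E+2\alpha^2\Lambda+2\alpha\sqrt{2\Lambda\mathcal E}\le(1+4\alpha^2)\Lambda.\qedhere
\]
\end{proof}

From here on, implied constants may depend on all parameters except $k$ and the instance.

\begin{lemma}\label{lem:list}
In the setting of Lemma \ref{lem:pattern} there is a list of $O(\log k)$ $(M,\delta)$-patterns over which, for all $v$ and $q$, the average of $\load(v)$ is at most $(1+\varepsilon)/k$, that of $\cov(q)$ is at least $\act(q)-3\sigma$, and that of $\defect(q)$ is at most $3\sigma$.
\end{lemma}

\begin{proof}
Choose $\alpha$ with $M(40F^2+1)\alpha\le\sigma$. A label is a sequence of $N$ independent samples from Lemma \ref{lem:pattern}. A cell is \emph{overloaded} in a label if one of its vertices has average load above $(1+\varepsilon)/k$. A label is good for $q$ if its average of $\cov(q)$ is at least $\act(q)-2\sigma$, its average of $\defect(q)$ is at most $2\sigma$, and at most $\alpha k$ cells at $q$ are overloaded.

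The load of a vertex depends only on which options pass through it. So a cell has at most $2^F$ different load variables, each in $[0,M/k]$. By Chebyshev's and Markov's inequalities, for a large constant $N$ a label is bad for $q$ with probability at most $\alpha/3$. Apply Lemma \ref{lem:label} to the graph on the tasks in which each $V(K)$ is a clique, with $\Delta=4F^2k$.

For each labelling and each $i\le N$ we form a pattern. If all of $V(K)$ has one label, and $K$ is not overloaded in it, the uses in $K$ take their weights from the $i$th pattern of that label. All other uses get weight zero. Two tasks share a slot if they have the same label and share a slot in its $i$th pattern. The three conditions on a pattern are inherited, and the bound on loads is immediate.

Compare the new pattern with the $i$th pattern of the label of $q$. The value $\need(q)$ has not grown, and $\cov(q)$ has fallen by at most $M/k$ for each zeroed cell at $q$. On average over the labellings, there are at most $2Fk\cdot2F\cdot10\alpha+\alpha k$ such cells. So the two averages for $q$ worsen by at most $\sigma$.
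\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:realize}]
Choose $\sigma\le\xi/6$ with $9\sigma F(5F^3/\varepsilon)^F\le\varepsilon/(12F^2)$. This fixes $\eta$. Choose $\delta$ small enough for the application of Theorem \ref{thm:PS} below, and let the list in Lemma \ref{lem:list} have $n_0$ patterns. Put $m=\lfloor(1-4\varepsilon)k/n_0\rfloor$ and $k'=mn_0$.

\medskip\noindent\emph{The reserve.}
As in \cite{HaOl}, low resistance lets us apply Theorem \ref{thm:KS}. Give each cell $K$ a block diagonal matrix with the following blocks.
\begin{itemize}
\item For each $t$, the Laplacian in $H_t$ of the links of $K$ in $E_t$, multiplied on both sides by $L_t^{-1/2}$. Here $L_t$ is the Laplacian of $E_t$, restricted to its range.
\item For each pattern and each task with $\cov(q)\ge\sigma$, the fraction of $\cov(q)$ that comes from $K$.
\item For each task, the fraction of its options that lie in $K$.
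\end{itemize}
These matrices sum to $I$, and each has trace at most $rk^{-1/2}+O((\log k)/k)$. Partition the cells into $1/\rho$ classes by Theorem \ref{thm:KS}. The upper bounds on all classes force each class to have sum $\rho I+o(1)$ in norm. Let $R$ be one class. Testing the first kind of block on indicator vectors gives (ii). Outside $R$, each task keeps at least $k/(2F)$ options, and each value $\cov(q)\ge\sigma$ keeps a $1-\rho+o(1)$ fraction of itself.

\medskip\noindent\emph{Allocating the other cells.}
Let $K\notin R$ contain an option. For each pattern and each use in $K$, multiply the weight of the use by $m/((1-\rho)(1-\varepsilon))$. Over the pairs (pattern, use) whose footprint contains a given vertex, these numbers sum to at most $(1-4\varepsilon)(1+\varepsilon)/(1-\varepsilon)^2\le1$.

Subtrees of a tree have the Helly property and a perfect intersection graph. So these numbers are the marginals of a random family of pairs with disjoint footprints. With probability $1-\varepsilon$, select such a family. Otherwise make one uniformly random option in $K$ \emph{spare}.

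Use Theorem \ref{thm:BF} to fix these choices while keeping the following counts within $O(1)$ of their means. For each task we count its spare options. For each pattern we count the selected uses involving a given task, those involving a given pair of tasks, and those having a given task as a successor. In particular, every task gets at least $\varepsilon k/(3F^2)$ spare options.

The selected uses of one pattern form a hypergraph on its slots, with edges of size at most $F$. Its degrees are at most $(1+o(1))m$ and its codegrees at most $3\delta m$. The slot of $q$ has degree at least $(\cov(q)-2\sigma)m$. By Theorem \ref{thm:PS} the hypergraph splits into at most $(1+\sigma)m$ matchings, and we keep $m$ of them, adding empty ones if necessary. Over all patterns this gives $k'$ matchings. Let $G_i$ initially consist of the links of the $i$th.

Of the $m$ matchings of one pattern, at least $(\cov(q)-3\sigma)m$ contain an option of $q$. So at least $(\act(q)-6\sigma)k'$ do so in total. Call $(q,i)$ a \emph{request} if the $i$th matching contains an option with successor $q$, but no option of $q$. One pattern creates at most
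\[
\min\{2\need(q)m+O(1),\ (1-\cov(q)+3\sigma)m\}\le(2\defect(q)+3\sigma)m
\]
requests for $q$, so there are at most $9\sigma k$ in total.

\medskip\noindent\emph{Meeting the requests.}
We meet a request $(q,i)$ by adding to $G_i$ the link of an unused spare option of $q$. If that option has a successor $q'$, it creates a request $(q',i)$ for the next round.

Suppose that in some round each task has at most $n$ requests and at least $\varepsilon k/(4F^2)\ge n$ unused spare options. Spreading the requests of each task evenly over these options sends at most $4F^3n/\varepsilon$ to any successor. By integrality of flows, we can assign distinct options so that each task has at most $5F^3n/\varepsilon$ requests in the next round.

There are at most $F$ rounds. By the choice of $\sigma$, no task receives more than $\varepsilon k/(12F^2)$ requests in all, so the supply of spare options lasts. At the end, every task with an option in the $i$th matching has a run in $G_i$. This proves (i).
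\end{proof}

\subsection{Rounding Theorem Proof Part 3: Joining the components}

Put $C=8r/\rho$ and $\tau=\rho/(96r)$. Apply Lemma \ref{lem:local}, and then Lemma \ref{lem:realize}. Note that $\eta$ depends only on $r$ and $\varepsilon$.

We let each cell of $R$ give at most one link to one of the $G_i$, as in the use of hypergraphic matroids in \cite{FKK}. For a partition $Q$ of $T$, let $c_i(Q)$ be the number of components of $G_i/Q$, and let $e(Q)$ count the links of $R$ that join different parts. Consider the direct sum, over $i$, of the cycle matroid of $H$ with the components of $G_i$ contracted. By Rado's theorem, all the $G_i$ can be made connected if, for every $Q$, at least $\sum_i(c_i(Q)-1)$ cells of $R$ have a link joining different parts. So it suffices to show, for $|Q|\ge2$, that
\begin{equation}\label{eq:rado}
\sum_i(c_i(Q)-1)\le e(Q)/r.
\end{equation}

For a part $Y$, take the last $t$ for which $Y$ is a union of nodes of $H_t$. Then $Y$ splits $N_t$. By Lemmas \ref{lem:local}(i) and \ref{lem:realize}(ii), at least $\rho k/4$ links of $R$ leave $Y$. Hence $e(Q)\ge\rho k|Q|/8$.

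Let $Q_t$ be the finest common coarsening of $Q$ and the partition into nodes of $H_t$. Then $Q_{t+1}$ arises from $Q_t$ by merging the $s_t$ parts that meet $N_t$. Let $b_t$ of these be large, and let $c_{i,t}$ components of $G_i/Q_t$ meet $N_t$. We have $\sum_t(s_t-1)=|Q|-1$ and $\sum_t(c_{i,t}-1)=c_i(Q)-1$.

Give each part of $Q$ a mass equal to the number of links of $R$ leaving it, divided by $\rho Ck/2$. A large part of $Q_t$ has total mass at least $1$. So the sum of $\min\{1,\text{mass}\}$ over the parts of $Q_t$ drops by at least $\max(b_t-1,0)$ at step $t$. It starts at no more than $4e(Q)/(\rho Ck)$. Lemma \ref{lem:local}(ii) now gives
\[
\sum_i(c_i(Q)-1)\le k\Bigl(\frac{4e(Q)}{\rho Ck}+6\tau|Q|\Bigr)\le\Bigl(\frac4{\rho C}+\frac{48\tau}\rho\Bigr)e(Q)=\frac{e(Q)}r.
\]
This is \eqref{eq:rado}, and the Rounding Theorem follows. \qed

\section{Steiner Tree Packing}\label{sec:pack}

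It remains to bring an arbitrary instance within the hypotheses of the Rounding Theorem. The first lemma bounds the width. It combines Lau's decomposition along minimum cuts \cite{Lau} with the idea of Borchers and Du \cite{BD} of cutting trees at randomly chosen levels.

\begin{lemma}\label{lem:width}
For every $0<\varepsilon<1$ there is $r$ such that the following holds for large $\lambda$. If $T$ is $\lambda$-edge-connected in $G$, then by deleting, splitting off and subdividing edges we can obtain an instance of width $r$ in which $T$ is $(1-\varepsilon)\lambda$-edge-connected.
\end{lemma}

\begin{proof}
Delete edges and split off at non-terminals for as long as $T$ stays $\lambda$-edge-connected, discarding isolated vertices. No cut edge remains, so by Mader's theorem every non-terminal has degree three. We subdivide the edges between terminals only at the very end.

\medskip\noindent\emph{A tree of pieces.}
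We build a tree $\cT$ with leaf set $T$. Its other vertices are called \emph{pieces}, and each non-terminal is placed in a piece. An edge of $G$ \emph{crosses} the edges of $\cT$ on the path between its ends. We require that every edge of $\cT$ between two pieces is crossed exactly $\lambda$ times. The components of $\cT-X$ are the \emph{branches} at a piece $X$. Let $G_X$ arise from $G$ by identifying each branch to one terminal.

Start with a star. Suppose that an edge $e$ joins two non-terminals of a piece $X$. If the terminals of $G_X-e$ were $\lambda$-edge-connected, we could concatenate edge-disjoint paths across the cuts of size $\lambda$, and $T$ would be $\lambda$-edge-connected in $G-e$. So $e$ lies in a cut of $G_X$ of size $\lambda$ that separates terminals, and we split $X$ along this cut. Repeat until no such edge remains.

The three edges at a non-terminal now enter three different branches. Indeed, if two entered a branch that is a single terminal, one of them could be deleted. If two entered any other branch, moving the vertex into it would give a cut smaller than $\lambda$. Hence a non-backtracking walk in a cell never reverses direction in $\cT$. So every cell is a tree that passes through each piece at most once. We view $G_X$ as a $\lambda$-edge-connected hypergraph on the branches, with hyperedges of size two or three.

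Root $\cT$ at a piece. For any other piece $X$, let $\partial X$ be the set of $\lambda$ edges crossing the edge to its parent. A \emph{fork} of $X$ is a non-terminal of $X$ with an edge in $\partial X$. That edge is its \emph{stem}, and the other two are its \emph{legs}. A leg runs down to a terminal or is the stem of a lower fork.

\medskip\noindent\emph{Choosing the edges to delete.}
Put $\theta=\varepsilon/14$. A fork of $W$ is \emph{stray} if, for some piece $X$ below $W$ with $|\partial X\cap\partial W|\ge\theta\lambda$, it is one of fewer than $\theta^2\lambda$ forks of $W$ with a leg in $\partial X$. The highest such pieces $X$ use disjoint subsets of $\partial W$. So there are at most $1/\theta$ of them, and $W$ has at most $\theta\lambda$ stray forks.

We declare one leg of each fork \emph{weak} and the other \emph{strong}. For stray forks we work downwards. Of the two branches entered by the legs, the weak leg takes one entered by no more weak legs of higher stray forks than the other. By induction, each $\partial X$ contains at most $2\theta\lambda$ weak legs of stray forks: a branch that gains new ones had at most half of the old ones.

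Every other fork chooses its weak leg uniformly at random. These forks form a binary forest. The child of a fork along a leg is the first non-stray fork reached by following that leg down, leaving each stray fork by its strong leg. Put $d=\lceil4/\theta\rceil$. Each fork whose depth in the forest is divisible by $d$ picks a uniform $j\in\{0,\dots,d-1\}$, and \emph{selects} its descendants at distance $j$.

A fork is \emph{passive} if it is stray, or selected, or the child of a passive fork along the strong leg. A non-stray fork is passive with probability at most $\sum_j2^{-j}/d\le\theta/2$. Whether it is passive depends only on the choices made at it and at its $2d$ nearest ancestors.

For each piece $W$, consider the set of all its forks and, for each $X$ below $W$, the set of its forks with a leg in $\partial X$. The corresponding sets of legs are laminar, so these are at most $4\lambda+1$ different sets. For each such set $Z$ with $|Z|\ge\theta^2\lambda$, we ask that it contain at most $\theta|Z|$ passive non-stray forks. The forks of $W$ lie in different cells, so this fails with probability at most $e^{-\theta^4\lambda/2}$. Each such event shares random choices with $O_d(\lambda^2)$ others. By the Lov\'asz Local Lemma, all the requirements can be met.

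Now work downwards, and delete the weak leg of every passive fork whose stem has not been deleted. Call the result $G'$. Every non-terminal keeps degree at least two. Follow a downward path in $G'$, ignoring its first fork. Among any $2d$ consecutive non-stray forks one is selected, and from there on every fork has degree two. So the cells of $G'$ have boundedly many leaves in terms of $d$.

\medskip\noindent\emph{Each piece loses little.}
At most $5\theta\lambda$ edges of $\partial X$ are deleted. Stray forks account for at most $2\theta\lambda$. The other forks of pieces with at least $\theta^2\lambda$ legs in $\partial X$ account for at most $\theta\lambda$. Among the remaining pieces that have a non-stray fork with a leg in $\partial X$, let $W$ be the lowest. It contributes fewer than $\theta^2\lambda$ legs. All legs from higher pieces lie in $\partial X\cap\partial W$, which has fewer than $\theta\lambda$ edges because that fork is not stray.

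Also, $X$ has at most $2\theta\lambda$ passive forks. So all but $7\theta\lambda$ hyperedges of $G_X$ are intact in $G'$.

\medskip\noindent\emph{The losses do not accumulate.}
Let $\emptyset\ne Y\subsetneq T$. Call a branch \emph{pure} if its terminals all lie in $Y$ or all lie outside $Y$. An intact hyperedge that meets two pure branches of opposite kinds extends, inside its cell and inside those branches, to a path of $G'$ from $Y$ to $T\setminus Y$.

If every edge of $\cT$ has a pure side, orient each edge away from a pure side, and each leaf edge away from its leaf. At a sink all branches are pure, and we get $(1-7\theta)\lambda$ edge-disjoint paths.

Otherwise, the edges of $\cT$ with no pure side form a subtree. At a leaf $X$ of this subtree, all branches but one are pure, and both kinds occur. Each kind is left by at least $\lambda$ hyperedges of $G_X$, and only $\lambda$ hyperedges meet the impure branch. So at least $\lambda/2$ hyperedges meet both kinds. This gives $(1/2-7\theta)\lambda$ paths that avoid the impure branch. Two leaves of the subtree give $(1-14\theta)\lambda$ edge-disjoint paths.
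\end{proof}

The second lemma places the random tree inside a sparse sample. Its repair of deficient fundamental cuts follows Karlin, Klein, Oveis Gharan and Zhang \cite{KKOZ}.

\begin{lemma}\label{lem:sample}
For all $r$, $\eta>0$ and $0<\varepsilon<1/10$ there is $D$ with the following property. Let $T$ be $\lambda$-edge-connected in an instance of width $r$, where $\lambda\ge D$. Then there are jointly distributed $\cG$ and $S$, where $\cG$ contains each cell independently with some probability $p\le D/\lambda$ and $S$ is a $T$-tree, such that
\begin{enumerate}
\item each non-terminal lies in $S$ with probability at most $(1+6\varepsilon)\gamma/\lambda$;
\item for each cell $K$, the probability that $S$ uses $K$ and $K\notin\cG$ is at most $\eta/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Double every edge, and split off all non-terminals by Mader's theorem. This gives a $2\lambda$-edge-connected graph $J$ on $T$. Each cell yields at most $r$ edges of $J$, and these can be routed through the cell using each of its edges at most twice.

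Fix a small $\tau>0$, and then a large integer $D$. Put $N=\lceil1/\varepsilon\rceil$, $D'=D/N$ and $m=\lfloor(1-\varepsilon)D'\rfloor$. Take $N$ independent samples of the cells, each at rate $D'/\lambda$, and let $\cG$ be their union. Let $J_i\subseteq J$ consist of the edges from the $i$th sample. For a partition $Q$ of $T$ with $n+1$ parts, put
\[
\mu_i(Q)=\max_P\bigl(m(|P|-1)-e_i(P)\bigr),
\]
where $P$ ranges over the coarsenings of $Q$ and $e_i(P)$ counts the edges of $J_i$ between parts of $P$. This is the number of edges that $J_i/Q$ lacks for $m$ disjoint spanning trees.

We claim that $\E\mu_i(Q)\le2\tau mn$. We may restrict attention to the edges of $\lambda$ disjoint spanning trees of $J/Q$, which involve at most $\lambda n$ cells. Suppose that $\mu_i(Q)>\tau mn$. A maximizing $P$ has $|P|-1>\tau n$ and $e_i(P)<(1-\varepsilon)D'(|P|-1)$. Its parts are connected in $J_i/Q$, so $P$ is generated by edges from at most $n$ sampled cells. For a fixed $P$ we have $\E e_i(P)\ge D'(|P|-1)$, and conditioning on some cells being sampled only increases $e_i(P)$. Chernoff's inequality and a union bound give
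\[
\Pr[\mu_i(Q)>\tau mn]\le\sum_{j\le n}\frac{(2^rD'n)^j}{j!}\,e^{-\varepsilon^2\tau D'n/2r}\le\bigl(e\,2^rD'e^{-\varepsilon^2\tau D'/2r}\bigr)^n\le\tau
\]
for $n\ge1$. As $\mu_i(Q)\le mn$ always, the claim follows.

We complete $J_i$ to a multigraph with $m$ disjoint spanning trees by adding copies of edges of $J$. Given costs $c\ge0$ on $J$, let $Q_s$ be the partition into components of the edges of cost at most $s$. The greedy algorithm in the $m$-fold matroid union finds a completion of cost $\int\mu_i(Q_s)\,ds$. In expectation this is at most $2\tau m$ times the cost of a minimum spanning tree, so at most $2\tau m\,c(J)/\lambda$. By minimax, some randomized rule adds at most $2\tau m/\lambda$ copies of each edge in expectation. Apply it independently to each sample, and fix the $m$ trees of each.

Consider an edge of one of these $Nm$ trees. If its fundamental cut has fewer than $2(1-3\varepsilon)D$ edges in the other $N-1$ samples together, add $2D$ more copies of it. Those samples are independent of the tree and have at least $2(1-\varepsilon)D$ edges in the cut in expectation. So this happens with probability at most $e^{-\varepsilon^2D/r}$. An edge of $J$ lies in at most $2D/\lambda$ of the trees in expectation. In all, it receives at most
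\[
\bigl(2\tau D+4D^2e^{-\varepsilon^2D/r}\bigr)/\lambda\le3\tau D/\lambda
\]
added copies in expectation. Every cut is either a fundamental cut of one of the trees or is crossed twice by each of them. So the samples and the added copies form a $2(1-3\varepsilon)D$-edge-connected multigraph.

Build a subcubic instance on $T$ with one copy of a cell for each sample containing it, and one for each added copy of one of its $J$-edges. In it $T$ is $(1-3\varepsilon)D$-edge-connected. So it has a random $T$-tree that contains each non-terminal with probability at most $\gamma/((1-3\varepsilon)D)$. Let $S$ be a $T$-tree inside its projection to $G$.

A cell has at most $(1+3r\tau)D/\lambda$ copies in expectation, which gives the first bound when $3r\tau\le\varepsilon$. A cell outside $\cG$ has only added copies, and a tree that uses a copy contains one of its at most $r$ neighbours of $T$. So the second probability is at most $3r^2\tau\gamma/((1-3\varepsilon)\lambda)$, which is at most $\eta/\lambda$ for small $\tau$.
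\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $0<\varepsilon<1/10$. Take $r$ from Lemma \ref{lem:width}, then $\eta$ from the Rounding Theorem, and then $D$ from Lemma \ref{lem:sample}. Let $T$ be $\lambda$-edge-connected in $G$, with $\lambda$ large. Lemmas \ref{lem:width} and \ref{lem:sample} give an instance that satisfies the hypotheses of the Rounding Theorem with
\[
k=\Bigl\lfloor\frac{(1-\varepsilon)\lambda}{(1+6\varepsilon)\gamma}\Bigr\rfloor.
\]
It has $(1-5\varepsilon)k$ edge-disjoint $T$-trees, and undoing the splittings and subdivisions gives as many in $G$. Letting $\varepsilon\to0$, we obtain $\limsup f(k)/k\le\gamma$.

For the converse, take a subcubic instance with costs $c$. Let $x\ge0$ be any rational solution of the cut relaxation: $x(Z)\ge1$ for every set $Z$ of non-terminals whose removal disconnects $T$. Let $n$ be the least multiple of the common denominator of $x$ that is at least $f(k)$. Subdivide each edge between two non-terminals. Then replace each original non-terminal $v$ by $nx(v)$ copies with the same neighbours.

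Consider an edge cut that separates terminals. The vertices $v$ with neighbours on both sides form a set $Z$ as above, and each of their copies contributes an edge to the cut. So $T$ is $n$-edge-connected, and there are $k$ edge-disjoint $T$-trees. Each copy has degree at most three, so it lies in at most one of them. One of the trees therefore projects to a subgraph that connects $T$ and costs at most $(n/k)\sum_vc(v)x(v)$.

Since $n=f(k)+O(1)$, the integrality gap of the relaxation is at most $\liminf f(k)/k$. If $T$ is $\lambda$-edge-connected, the constant vector $1/\lambda$ is feasible, so $\gamma$ is at most this gap. Hence $\gamma$, the integrality gap and $\lim f(k)/k$ are all equal.
\end{proof}

\end{document}
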